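\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title[Brunet-Derrida behavior of the Anderson transition]{Brunet-Derrida behavior of the Anderson transition on random regular graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

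\begin{document}

\begin{abstract}
We study the Anderson model on a random regular graph with $N$ vertices and fixed degree, and determine how many vertices a typical eigenvector occupies. Let $\eps$ be the stability exponent whose sign distinguishes the two phases on the infinite tree. The answer is $N^{D+o(1)}$, where $D=0$ if $\eps\log^2N\le a_c$, and $D=1-\sqrt{a_c/(\eps\log^2N)}$ otherwise, for an explicit $a_c>0$. Thus, at fixed energy and disorder, there is no intermediate phase with $0<D<1$. Moreover, the transition of the finite graph is shifted by an amount of order $(\log N)^{-2}$, like the speed of a branching-selection system with $N$ particles. The results cover Cauchy disorder of any strength at any degree. At large degree, they cover the transition region for a class of laws that includes the Gaussian.
\end{abstract}

\maketitle

\section{Introduction}

In~\cite{AAT}, R.~Abou-Chacra, P.~W.~Anderson and D.~J.~Thouless located the localization transition of the Anderson model on an infinite regular tree. The natural finite version of this tree is a random regular graph with $N$ vertices, and two incompatible predictions have been made for its eigenvectors. Simulations and replica arguments~\cite{BRT,DAKS,KAI} suggest a whole range of disorder where eigenvectors are extended but non-ergodic, meaning that they occupy $N^D$ vertices with $0<D<1$. Supersymmetric computations and other simulations~\cite{FM,TMS,TM} indicate that this is only a finite-size effect. In this second picture, at distance $\eps$ from the transition, an eigenvector occupies $N\exp(-c\,\eps^{-1/2})$ vertices when this number is large, and is localized otherwise. The transition would then be shifted by an amount of order $(\log N)^{-2}$. This is the order of the shift found by Brunet and Derrida~\cite{BD} for the speed of a front made of $N$ particles, and proved in~\cite{Ber,BG}. The analogy between the Anderson transition on a tree and fronts is developed in~\cite{MG}.

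On the tree, much is known rigorously: localization at strong disorder~\cite{AM}, delocalization at weak disorder~\cite{Kle,FHS,DS}, an almost sharp criterion~\cite{AW}, and the existence of mobility edges at large degree~\cite{AL}. For the related $\HH^{2|2}$ model on a tree, near-critical estimates were derived from branching random walks in~\cite{PW}. On random regular graphs, \cite{AM} applies at strong disorder, and quantum ergodicity holds at weak disorder~\cite{AS}. The work closest to ours is that of Liu and Lopatto~\cite{LL}, who transfer the phase diagram of~\cite{AL} from the tree to random regular graphs with Gaussian disorder. Local convergence to the tree, however, only controls sums over many eigenvectors. We know of no result that determines $D$ up to the transition, or that identifies the shift. This paper does both.

Fix $K\ge2$, and let $\mathbf A$ be the adjacency matrix of a uniform simple $(K+1)$-regular graph on $N$ vertices. For $W>0$, let
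$$H:=-\mathbf A+W\operatorname{diag}(V_x),$$
where the $V_x$ are i.i.d. with density $\rho$. For an energy $E$, put $U_x:=WV_x-E$. We let $(E,W)$ vary in a compact set $\cK\subset\R\times(0,\infty)$, and make two assumptions.
\begin{itemize}
\item[(A1)] The density $\rho$ is continuous, positive, of bounded variation, and $O(x^{-2})$ at infinity.
\item[(A2)] Run the recursion $X_v=1/(U_v-\sum_{v'\text{ child of }v}X_{v'})$ through $r$ generations of the $K$-ary tree, from arbitrary real boundary values. Then the law of the value at the root is within total variation distance $Ce^{-cr}$ of a law $\mu=\mu_{E,W}$, uniformly on $\cK$.
\end{itemize}
We check in Section~\ref{s:examples} that (A2) always holds for the Cauchy density. It also holds for every Lipschitz density satisfying (A1), provided that $W\ge2$ and $W^2\ge C_\rho K\log W$ on $\cK$. For large $K$ this includes the region $W\asymp K\log K$ where the transition takes place~\cite{Bap,AL}.

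Let $\xi:=U-X_2-\cdots-X_K$, where the terms are independent, $U$ is a copy of $U_x$, and the $X_j$ have law $\mu$. On $L^\infty(\R)$, consider the transfer operator of~\cite{AAT}, in the form
$$\cL_\beta u(t):=\E\Big[J(\xi,t)^\beta\,u\Big(\frac1{\xi-t}\Big)\Big],\qquad J(x,t):=\frac{1+t^2}{1+(x-t)^2}.$$
Let $\lambda_\beta$ be its leading eigenvalue, and define the following functions of $(E,W)$:
$$\eps:=\log(K\lambda_{1/2}),\qquad \sigma^2:=\frac{d^2\log\lambda_\beta}{d\beta^2}\Big|_{\beta=1/2},\qquad \alpha_N:=\frac{2\eps\log^2N}{\pi^2\sigma^2}.$$
We shall see that $\sigma^2>0$. The criterion of~\cite{AAT} for delocalization is $\eps>0$.

Let $(E_j,\psi_j)$ be the eigenvalues and unit eigenvectors of $H$. To measure the size of eigenvectors, we pick an eigenvalue $E_j$ in an interval $I$, then a vertex $x$ with probability $\psi_j(x)^2$, and record $\mathsf E:=E_j$ and $\cN:=\psi_j(x)^{-2}$. Precisely, the law $\Q$ of this pair is given by
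$$\Q\big((\mathsf E,\cN)\in S\big):=\frac{\E\sum_{j:E_j\in I}\sum_x\psi_j(x)^2\,\mathbf 1\{(E_j,\psi_j(x)^{-2})\in S\}}{\E\,\#\{j:E_j\in I\}}.$$
For a vector spread evenly over $k$ vertices, $\cN=k$. In Theorems~\ref{t:main} and~\ref{t:polylog} we assume (A1) and (A2). The limits are taken as $N\to\infty$, uniformly over $W$ and intervals $I$ of positive length such that $I\times\{W\}\subset\cK$.

\begin{theorem}\label{t:main}
Let $D_N:=0$ if $\alpha_N\le1$, and $D_N:=1-\alpha_N^{-1/2}$ if $\alpha_N>1$. Then
$$\frac{\log\cN}{\log N}-D_N(\mathsf E,W)\longrightarrow0\quad\text{in $\Q$-probability.}$$
\end{theorem}

At fixed $(E,W)$, the limit of $D_N$ is $0$ when $\eps\le0$ and $1$ when $\eps>0$. On both sides we have more precise bounds.

\begin{theorem}\label{t:polylog}
For every $\delta_1>0$, there exists $C$ such that the following holds.
\begin{itemize}
\item[(i)] If $\alpha_N\le1-\delta_1$ on $I\times\{W\}$, then $\Q(\cN\le\log^CN)\to1$.
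\item[(ii)] If $\eps\ge\delta_1$ on $I\times\{W\}$, then $\Q(\cN\ge N/\log^CN)\to1$.
\end{itemize}
\end{theorem}

The last theorem expresses the shift in terms of the disorder.

\begin{theorem}\label{t:cauchy}
Let $\rho$ be the Cauchy density and $K\ge2$. The function $W\mapsto\eps(0,W)$ has a negative derivative and a unique zero $W_c$. Let $b_c$ be the value of $\pi^2\sigma^2/(2|\partial_W\eps|)$ at $(0,W_c)$. Fix $b\in\R$, and take $W=W_c-b/\log^2N$ and $I=[-\log^{-3}N,\log^{-3}N]$. Then, in $\Q$-probability,
$$\frac{\log\cN}{\log N}\longrightarrow\begin{cases}0&\text{if }b\le b_c,\\ 1-\sqrt{b_c/b}&\text{if }b>b_c.\end{cases}$$
\end{theorem}

The strategy comes from B\'erard's paper~\cite{Ber}. One compares the nonlinear system with its linearization confined to a tube of width of order $\log N$, a confinement which costs about $(\log N)^{-2}$ per step. When the confined system decays, a first moment estimate gives one bound. When it grows, it would violate a hard constraint unless the nonlinearity intervened, and this gives the other bound. In~\cite{Ber} the constraint is the number of particles. Here it is the uniqueness of a greedy path.

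Section~\ref{s:not} sets up notation, and Section~\ref{s:elem} collects elementary properties. Section~\ref{s:cycles} controls the cycles of the graph. The upper and lower bounds on $\cN$ occupy Sections~\ref{s:upper} and~\ref{s:lower}, the latter ending with the proof of Theorems~\ref{t:main} and~\ref{t:polylog}. Section~\ref{s:examples} treats (A2) and Theorem~\ref{t:cauchy}, and Section~\ref{s:remarks} comments on the results.

\section{Notations and definitions}\label{s:not}

Fix $\delta\in(0,1/5)$. We write
$$L:=\log N,\qquad\theta:=L^A,\qquad\eta:=\theta/N,\qquad z:=E+i\eta,$$
where $A$ is a large constant, and $N$ is large depending on $A$. Positive constants $c,C$ may depend on $K,\rho,\cK,\delta$, but not on $A$. Hence a factor $L^C\theta^{-c}$ can be made smaller than any prescribed power of $1/L$. The abbreviation w.h.p. means ``with probability tending to one, uniformly in the parameters''.

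\subsection{The hyperbolic plane}
Let $\dist$ be the hyperbolic distance on the upper half-plane $\HH$, and $d(w):=\dist(w,i)$. Then $2\cosh d(w)=(1+|w|^2)/\Im w$ and $\Im w\ge e^{-d(w)}$. For real $x$, the map $f_x(w):=1/(x-w)$ is an isometry. Let
$$\omega(dt):=\frac{dt}{\pi(1+t^2)},\qquad\cP(w,t):=\frac{(1+t^2)\Im w}{|t-w|^2},\qquad\cP(w,\infty):=\Im w.$$
The Cauchy projection of $w$ is $\hat w:=\Re w+Z\Im w$, where $Z$ has law $\omega$ and is drawn afresh for each projection. Its law is $\cP(w,t)\,\omega(dt)$, and
\begin{equation}\label{e:proj}
\widehat{w_1+w_2}\overset{d}=\hat w_1+\hat w_2,\qquad\widehat{f_x(w)}\overset{d}=f_x(\hat w).
\end{equation}
For earlier uses of this projection on trees, see~\cite{MD,DS}.

\subsection{Graphs with free half-edges}
Give $K+1$ half-edges to each of $n$ vertices. Choose uniformly an ordered list of $m$ distinct half-edges, called free, and match the others uniformly; we assume that $(K+1)n-m$ is even. We call $\cG(n,m)$ the resulting multigraph with i.i.d. potentials, and write $\P_{n,m}$ and $\E_{n,m}$ accordingly. We always have $n\ge N/2$ and $m\le L^C$. The graph of the introduction is $\cG(N,0)$ conditioned on being simple, an event of probability at least $c$~\cite{Bol}.

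Let $G:=(H-z)^{-1}$, let $o_j$ be the vertex carrying the $j$-th free half-edge, and put
$$\G_{jk}:=G(o_j,o_k),\qquad y_j:=\Im\G_{jj}.$$
The law of $\G$ is invariant under permutations of the indices. The matrix $\Im G$ is positive, and the Ward identity reads $\eta\sum_x|G(o,x)|^2=\Im G(o,o)$.

Let $T$ be a subtree of the $K$-ary tree containing the root, with $|T|\le L^C$. To \emph{explore} $T$, start at $o_1$. At each vertex reached, label the $K$ other half-edges in uniformly random order, and follow those that correspond to edges of $T$. The exploration succeeds if it finds $|T|$ distinct vertices, which span no other edge and carry no other free half-edge. It fails with probability at most $L^C/N$. Given success, deleting these vertices leaves a graph with law $\cG(n-|T|,m+(K-1)|T|)$, called the \emph{base}. The original graph is recovered by gluing $T$, with independent potentials, to prescribed free half-edges of the base. The same holds for the exploration of a ball around a given vertex.

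Let $T'\subset T$, and delete $T\setminus T'$ from the glued graph. By Schur's formula, the restriction of the Green function to $T'$ is $G_{T'}=(H_{T'}-z-Q)^{-1}$. Here $Q(u,v)$ is the sum of the entries $\G_{jk}$ of the base, over $j$ glued to $u$ and $k$ glued to $v$. Dropping the terms $j\ne k$ defines the \emph{tree approximation} $G^0_{T'}$. Thus
\begin{equation}\label{e:E}
G_{T'}^{-1}=(G^0_{T'})^{-1}-\cE,\qquad\|\cE\|\le\sum_{j\ne k}|\G_{jk}|.
\end{equation}
Let $\Gamma_v:=G^0_{T'}(v,v)$, where $T'$ consists of $v$ and its descendants. Then
\begin{equation}\label{e:rec}
\Gamma_v=f_{U_v}\Big(i\eta+\sum_{v'\text{ child of }v}\Gamma_{v'}\Big),
\end{equation}
where a half-edge $j$ glued to $v$ counts as a child with value $\G_{jj}$.

Finally, fix $r\asymp\log L$ such that the bound in (A2) is at most $L^{-20}$. A complete $K$-ary tree with $r$ generations is called a \emph{bush}.

\section{Elementary properties of the model}\label{s:elem}

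\subsection{From eigenvectors to the Green function}
We start with a form of the standard weak $L^1$ bound (see~\cite{AM}).

\begin{lemma}\label{l:weak}
Let $Q$ be a $k\times k$ matrix with $\Im Q\ge0$. Let $\mathsf U$ be diagonal, with independent real entries whose densities are at most $\rho_*$. Then $\P(\|(\mathsf U-Q)^{-1}\|>t)\le10\rho_*k/t$.
\end{lemma}

\begin{proof}
Let $R_s:=(\mathsf U-Q-is)^{-1}$. Since $\Im R_0\ge0$,
$$\log(1+s^2\|R_0\|^2)\le\log|\det(1-isR_0)|^2=2\int_0^s\Im\operatorname{tr}R_{s'}\,ds'.$$
Averaging over the $x$-th entry gives $\E\Im R_{s'}(x,x)\le\pi\rho_*$. Take $s=1/t$ and apply Markov's inequality.
\end{proof}

By Schur's formula, the lemma applies to the restriction of a Green function to any set of vertices, given everything except the potentials on that set.

Fix a vertex $o$ of $\cG(N,0)$, and define $\Sigma$ and $h$ by
$$(H-\zeta)^{-1}(o,o)=\frac1{WV_o-\zeta-\Sigma(\zeta)},\qquad h:=\eta+\Im\Sigma(z).$$

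\begin{prop}\label{p:red}
For every Borel set $S$,
$$\Q((\mathsf E,\cN)\in S)\le C\sup_{E\in I}\P_{N,0}\big((E,1+\Sigma'(E))\in S\big).$$
Moreover, w.h.p., $h\le L$ and $h/\eta\le1+\Sigma'(E)\le2\theta^2L^2h/\eta$.
\end{prop}

\begin{proof}
The spectrum is a.s. simple. The eigenvalues with $\psi_j(o)\ne0$ are the solutions of $WV_o=E_j+\Sigma(E_j)$, and $\psi_j(o)^{-2}=1+\Sigma'(E_j)$. Since $\Sigma$ does not depend on $V_o$, a change of variables gives the spectral averaging formula
$$\E\sum_j\psi_j(o)^2\varphi(E_j,\psi_j(o)^{-2})=\int\E\Big[\frac1W\rho\Big(\frac{E+\Sigma(E)}W\Big)\varphi(E,1+\Sigma'(E))\Big]dE.$$
Lemma~\ref{l:weak}, applied to the neighbors of $o$, shows that $\Sigma(E)$ and $\Sigma(z)$ are tight, uniformly in the graph. So the denominator of $\Q$ is at least $cN|I|$, and $h\le L$ w.h.p. The first claim follows, since $\rho$ is bounded.

Up to a real constant, $\Sigma(\zeta)=\sum_kc_k/(E_k'-\zeta)$, where $c_k\ge0$ and the $E_k'$ are the eigenvalues with $o$ deleted. By Lemma~\ref{l:weak}, w.h.p. $|E_k'-E|\ge1/(NL)$ for all $k$. The last claim follows by comparing $\Sigma'(E)$ with $\Im\Sigma(z)/\eta$ term by term.
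\end{proof}

\subsection{The transfer operator}
Let $\nu$ be the density of $\xi$. We shall use the elementary bound
\begin{equation}\label{e:cau}
\int\frac{\omega(dx)}{1+|x-w|^2}\le\frac2{1+|w|^2}\qquad(\Im w\ge0).
\end{equation}

\begin{lemma}\label{l:transfer}
We have $c\le(1+x^2)\nu(x)\le C$. On a complex disc $|\beta-1/2|<c$, the eigenvalue $\lambda_\beta$ and an eigenfunction $u_\beta$ are analytic and bounded by $C$, and they are at least $c$ for real $\beta$. The function $u_{1/2}$ is continuous on the circle $\R\cup\{\infty\}$, uniformly over $\cK$. Finally, $c\le\sigma^2\le C$, and for small real $\tau$ the number $\lambda(\tau):=\lambda_{1/2\pm i\tau}$ is real and satisfies
\begin{equation}\label{e:taylor}
\log(K\lambda(\tau))=\eps-\sigma^2\tau^2/2+O(\tau^4).
\end{equation}
\end{lemma}

\begin{proof}
By (A2), $\mu$ has density $x^{-2}p(1/x)$, where $p$ is the density of $U-X_1-\cdots-X_K$. We have $p\le C$. So $\mu$ is uniformly tight, which gives $p\ge c$ on $[-1,1]$. Thus the density of $\mu$ is of order $x^{-2}$ for $|x|\ge1$, and the bounds on $\nu$ follow by convolution.

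By~\eqref{e:cau}, $\E J(\xi,t)\le C$, so $\cL_\beta$ is bounded and analytic for $0<\Re\beta<1$. Its kernel with respect to $\omega$ is
$$k_\beta(t,t')=\pi\nu(t+1/t')(1+t^2)^\beta(1+t'^{-2})^{1-\beta}=k_{1-\beta}(1/t',1/t).$$
If $\xi$ had law $\omega$, two steps of $k_0$ started from $t$ would give the Cauchy projection of $-1/(i-1/(i+t))$, a point in a fixed compact subset of $\HH$. Hence the iterated kernel $k_0^{(2)}$ is at most $C$. By symmetry the same holds for $k_1^{(2)}$, and by Cauchy-Schwarz for $k_{1/2}^{(2)}$.

In the other direction, $k_{1/2}(t,t')\ge c$ when $|t|\le1\le|t'|$. Considering the event $\{|\xi|\le2,\ |\xi-t|\ge1\}$ gives $\int_{|t'|\le1}k_{1/2}(t,t')\,\omega(dt')\ge c$ for all $t$. By symmetry, $\int_{|t|\ge1}k_{1/2}(t,t')\,\omega(dt)\ge c$ for all $t'$. Therefore $c\le k_{1/2}^{(3)}\le C$.

By Birkhoff's theorem~\cite{Bir}, such a kernel has a simple leading eigenvalue with a positive eigenfunction, and its normalized powers converge exponentially fast, with bounds depending only on $c$ and $C$. Analytic perturbation theory now gives the claims on $\lambda_\beta$ and $u_\beta$. For real $\beta$, the symmetry of the kernel makes $u_{1-\beta}(1/t)$ a positive left eigenfunction of $\cL_\beta$. Hence $\lambda_\beta=\lambda_{1-\beta}$, which gives~\eqref{e:taylor}.

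Write $t'=f_\xi(t)$. Differentiate the identity $\E[J^\beta u_\beta(t')/(\lambda_\beta u_\beta(t))]=1$ twice at $\beta=1/2$. Then integrate against the invariant law of the Markov kernel that it defines, which is proportional to $u_{1/2}(t)u_{1/2}(1/t)\,\omega(dt)$. We find that $\sigma^2$ is the mean of $(\log J+\phi(t')-\phi(t))^2$, where $\phi:=\partial_\beta\log u_\beta$ is bounded, under a law at least $cJ(x,t)^{1/2}\omega(dx)\,\omega(dt)$. As $\log J$ is unbounded, $\sigma^2\ge c$.

Finally,
$$\lambda_{1/2}u_{1/2}(t)=(1+t^2)^{1/2}\int\nu(x+t)(1+x^2)^{-1/2}u_{1/2}(1/x)\,dx$$
is locally Lipschitz, since $\nu$ has bounded variation. When $|t|\to\infty$, we have $J\to1$ and $t'\to0$ in probability, while $\E J\le C$. So $\lambda_{1/2}u_{1/2}(t)\to u_{1/2}(0)$, uniformly over $\cK$.
\end{proof}

\subsection{The linearized recursion}
When one child dominates the imaginary part in~\eqref{e:rec}, the recursion is close to the Markov chain on $\HH$ with transition operator $P\varphi(w):=\E\varphi(f_\xi(w))$. Define
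$$\Phi_\tau(w):=\Re\int u_{1/2-i\tau}(t)\,\cP(w,t)^{1/2+i\tau}\,\omega(dt),\qquad\Phi:=\Phi_0.$$

\begin{lemma}\label{l:sph}
For small real $\tau$, the following holds.
\begin{itemize}
\item[(i)] $P\Phi_\tau=\lambda(\tau)\Phi_\tau$.
\item[(ii)] $\Phi\asymp(1+d)e^{-d/2}$, and $\Phi_\tau$ and its hyperbolic gradient are bounded by $C\Phi$.
\item[(iii)] As $\tau\to0$, both $\Phi_\tau/\Phi-\sin(\tau d)/(\tau d)$ and the gradient of $\Phi_\tau/\Phi$ tend to $0$, uniformly on $\HH$ and over $\cK$.
\item[(iv)] $\int\Phi(f_x(w))^2\,\omega(dx)\le C\Phi(w)^2$.
\item[(v)] $\E_{n,m}\sqrt{y_1}\le C\,\E_{n,m}\Phi(\G_{11})$.
\end{itemize}
\end{lemma}

\begin{proof}
Under the substitution $t=f_x(s)$, we have $\omega(dt)=J(x,s)\,\omega(ds)$ and $\cP(f_x(w),t)J(x,s)=\cP(w,s)$. Hence
\begin{equation}\label{e:cov}
\int u(t)\cP(f_x(w),t)^\beta\omega(dt)=\int J(x,s)^{1-\beta}u(f_x(s))\cP(w,s)^\beta\omega(ds),
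\end{equation}
and averaging over $x=\xi$ proves (i).

Seen from $i$, the angle $\vartheta$ between $w$ and $t$ is uniform under $\omega$, and
$$\cP=\big(e^{-d}\cos^2(\vartheta/2)+e^d\sin^2(\vartheta/2)\big)^{-1}.$$
Also, the first two derivatives of $\log\cP(\cdot,t)$ along unit speed geodesics are bounded by $1$. These two facts give (ii).

For (iii), we may replace $u_{1/2-i\tau}$ by $u_{1/2}$, at a cost $O(\tau)$ in the ratio. If $d\le|\tau|^{-1/2}$, then $|\cP^{i\tau}-1|\le|\tau|^{1/2}$ and the first claim is clear. Otherwise $d$ is large, and the range $de^{-d}\le|\vartheta|\le1/d$ carries all but a fraction $O(\log d/d)$ of $\Phi$. On this range $u_{1/2}$ is constant up to $o(1)$, and $\cP=(4+o(1))e^{-d}\vartheta^{-2}$. With $s=-\log|\vartheta|$, the ratio is therefore
$$\frac1d\int_0^d\cos(\tau(2s-d))\,ds+o(1)=\frac{\sin(\tau d)}{\tau d}+o(1).$$
In particular, its oscillation on geodesic segments of length $1$ tends to $0$. Its second derivative there is bounded, so its first derivative tends to $0$.

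Since $2\cosh d(f_x(w))=(1+|x-w|^2)/\Im w$, the bound~\eqref{e:cau} gives $\int e^{-d(f_x(w))}\omega(dx)\le Ce^{-d(w)}$. This yields (iv), after splitting according to whether $d(f_x(w))\le d(w)$.

For (v), write $\G_{11}=f_U(w)$ with $w$ independent of $U$. By (A1), the mean over $U$ of $\sqrt{y_1}=\sqrt{\Im w}/|U-w|$ is at most $C\int\cP(w,s)^{1/2}\omega(ds)$. By~\eqref{e:cov}, the mean of $\Phi(f_U(w))$ is at least $c$ times this integral.
\end{proof}

Fix $\kappa>0$ such that $\sin(s)/s>2\kappa$ on $[0,(1-\delta)\pi]$ and $\sin(s)/s<-2\kappa$ on $[(1+\delta)\pi,3\pi/2]$. From now on,
$$1/L\le\tau\le\tau_0,$$
where $\tau_0$ is a small constant. In particular, the errors in Lemma~\ref{l:sph}(iii) are less than $\kappa$.

\begin{lemma}\label{l:bush}
Condition on the base. Let $\Gamma_2,\ldots,\Gamma_K$ be the values at the roots of $K-1$ disjoint bushes glued to it. Let $\xi':=U-\widehat{i\eta}-\sum_j\hat\Gamma_j$, with $U$ independent. If $|\varphi|\le\Phi$ and $\P(\mathcal H^c)\le CL^{-20}$, then for all $w\in\HH$,
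$$\big|\E[\varphi(f_{\xi'}(w));\mathcal H]-P\varphi(w)\big|\le CL^{-10}\Phi(w).$$
\end{lemma}

\begin{proof}
By~\eqref{e:proj}, $\hat\Gamma_j$ has the law given by the recursion of (A2), with random boundary values and potentials $U_v-\eta Z_v$. By (A1), each of these potentials is within $C\sqrt\eta$ of $U_v$ in total variation. So the density $\nu'$ of $\xi'$ satisfies $\|\nu'-\nu\|_1\le CL^{-20}$. As in Lemma~\ref{l:transfer}, $\nu'(x)\le C/(1+x^2)$. Conclude by Cauchy-Schwarz and Lemma~\ref{l:sph}(iv).
\end{proof}

\section{The effect of cycles}\label{s:cycles}

The Ward identity is the usual tool for bounding off-diagonal entries on random regular graphs (see~\cite{BHY}). Used directly, it gives $|\G_{12}|^2\lesssim y_1/\theta$. This is too weak here, since $\G_{12}$ has to be compared with imaginary parts that may be as small as $\eta$. We gain a second imaginary part by averaging over the potential at one vertex.

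\begin{prop}\label{p:cycles}
Let $m\ge K+3$ and $Y:=\eta+\max_{j\le K+3}y_j$. Then
\begin{gather}
\E_{n,m}|\G_{12}|^{1/2}\le C\theta^{-1/4}\big(\sqrt\eta+\E_{n,m}\sqrt{y_1}+\E_{n+1,m-K-1}\sqrt{y_1}\big),\label{e:cyc1}\\
\P_{n,m}\big(|\G_{12}|>\theta^{-1/15}Y\big)\le C\theta^{-1/15}.\label{e:cyc2}
\end{gather}
\end{prop}

\begin{proof}
Let $S:=\{o_2,\ldots,o_{K+3}\}$, $g:=\max_{2\le j\le K+3}|\G_{1j}|$ and $q:=g/Y$. Let $G_S$ be the restriction of $G$ to $S$, and $U_S$ the vector of potentials on $S$. By Lemma~\ref{l:weak}, there is a constant $C_0$ such that the event
$$\cB:=\{\|U_S\|\le C_0,\ \|G_S\|\le C_0\}$$
has probability at least $1/2$, given everything except $U_S$. We first show that, for $\gamma\in\{0,1/2\}$,
\begin{equation}\label{e:restricted}
\E_{n,m}\big[Y^\gamma q^2(1+q^2)^{\gamma-1};\cB\big]\le C\theta^{-1}\,\E_{n+1,m-K-1}\,y_1^\gamma.
\end{equation}

Choose a set $\Lambda$ of $K+1$ indices among $2,\ldots,K+3$, and glue a new vertex $x$ to these half-edges. Let $G^+$ be the new Green function, and $y^+:=\Im G^+(o_1,o_1)$. The new graph is $\cG(n+1,m-K-1)$, conditioned on the event that $x$ carries no loop and no free half-edge. This event has probability at least $1/2$. By exchangeability of the vertices and the Ward identity,
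\begin{equation}\label{e:ward}
\E\big[|G^+(o_1,x)|^2(y^+)^{\gamma-1}\big]\le\frac2{(n+1)\eta}\,\E_{n+1,m-K-1}\,y_1^\gamma.
\end{equation}
Put $g_\Lambda:=\sum_{j\in\Lambda}\G_{1j}$, $w:=i\eta+\sum_{j,k\in\Lambda}\G_{jk}$ and $R:=|g_\Lambda|^2/\Im w$. None of these depends on $U_x$. Schur's formula gives $G^+(x,x)=f_{U_x}(w)$, and
$$|G^+(o_1,x)|^2=R\,\Im f_{U_x}(w),\qquad y^+=\Im\big(\G_{11}+g_\Lambda^2f_{U_x}(w)\big)\le Y+R.$$
On $\cB$ we have $|w|\le C$, so the mean of $\Im f_{U_x}(w)$ over $U_x$ is at least $c$, however small $\Im w$ is. The left side of~\eqref{e:ward} is thus at least $c\,\E[R(Y+R)^{\gamma-1};\cB]$.

The $K+2$ sums $g_\Lambda$ determine $\G_{12},\ldots,\G_{1,K+3}$ linearly, and $\Im w\le CY$. So $R\ge cq^2Y$ for at least one $\Lambda$. Since $R(Y+R)^{\gamma-1}$ increases with $R$, summing over $\Lambda$ proves~\eqref{e:restricted}.

To remove the restriction to $\cB$, replace $U_S$ by an independent copy $U'_S$, and use primes for the new quantities. The resolvent identity gives
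\begin{equation}\label{e:resample}
g\le\big(1+C\|G_S\|\,\|U_S-U_S'\|\big)\,g'.
\end{equation}
The mean of $\|G_S\|^{1/2}\prod_{u\in S}(1+|U_u|)^{1/2}$ over $U_S$ is at most $C$. This is Lemma~\ref{l:weak}, applied with the densities tilted by $(1+|U_u|)^{1/2}$. Therefore
$$\E g^{1/2}\le2\,\E[g^{1/2};\cB']\le C\,\E[g'^{1/2};\cB']=C\,\E[Y^{1/2}q^{1/2};\cB].$$
Now $q^{1/2}\le\theta^{-1/4}+2\theta^{3/4}q^2(1+q^2)^{-1/2}$, so~\eqref{e:cyc1} follows from~\eqref{e:restricted} with $\gamma=1/2$.

Finally let $t\ge1$. Outside an event of probability $C/t$, each of $\|U_S\|$, $\|G_S\|$ and $g'$ is at most $t$. If $\cB'$ also holds, then $g\le Ct^2g'$ by~\eqref{e:resample}. Moreover $Y'\le Ct^4Y$, by the Ward identity and the formula
$$G'(\cdot,o_j)=G(\cdot,o_j)+\sum_{u\in S}G(\cdot,u)(U_u-U_u')G'(u,o_j).$$
So $q\le Ct^6q'$ in this case. Using~\eqref{e:restricted} with $\gamma=0$, we get
$$\P(q>1/t)\le2\,\P(q>1/t,\cB')\le C/t+Ct^{14}/\theta.$$
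Taking $t=\theta^{1/15}$ gives~\eqref{e:cyc2}.
\end{proof}

\section{The upper bound}\label{s:upper}

This section is the counterpart of the first moment argument in~\cite{Ber}, which itself builds on Pemantle~\cite{Pem}. The tube is the ball $\{d\le\ell\}$, where $\ell:=(1-\delta)\pi/\tau$.

\begin{prop}\label{p:upper}
If $K\lambda(\tau)\le1-L^{-3}$, then w.h.p. $h\le L^C(\eta+e^{-(1-\delta)\pi/\tau})$.
\end{prop}

The next lemma takes the place of a union bound over children. Call $\varphi$ \emph{$\delta_0$-regular} if $\varphi=\chi\int\cP(\cdot,t)^{1/2}\varpi(dt)$, where $\varpi$ is a finite positive measure on $\R\cup\{\infty\}$, and $\log\chi$ is $\delta_0$-Lipschitz for $\dist$. This property is preserved by composition with isometries.

\begin{lemma}\label{l:sub}
There is $\delta_0>0$ such that every $\delta_0$-regular $\varphi$ satisfies, for all $w_0,\ldots,w_k\in\HH$,
$$\varphi(w_0+\cdots+w_k)\le\sum_{j}\E\,\varphi\Big(w_j+\sum_{l\ne j}\hat w_l\Big).$$
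\end{lemma}

\begin{proof}
By induction and~\eqref{e:proj}, it is enough to treat two terms. By linearity, we may take $\varpi$ to be a point mass at $t$. After an affine change of variables and a normalization, we must show that, if $\varphi(i)=1$ and $0<b\le1$, then
\begin{equation}\label{e:two}
\varphi(i+ib)\le\E\varphi(i+bZ)+\E\varphi(Z+ib).
\end{equation}
Take $\delta_0\le1/10$, so that $\log\varphi$ is $3/5$-Lipschitz. The left side of~\eqref{e:two} is then at most $1+b$, and the right side is at least $1-Cb\log(2/b)+cb^{3/5}$. So~\eqref{e:two} holds for $b$ below an absolute constant $b_0$.

Suppose that~\eqref{e:two} fails along a sequence $\delta_0\to0$. By compactness and Fatou's lemma, there are $b\in[b_0,1]$ and $t\in\R\cup\{\infty\}$ such that $\varphi=\cP(\cdot,t)^{1/2}$ satisfies~\eqref{e:two} with $\ge$ in place of $\le$. For $t=\infty$ this reads $\sqrt{1+b}\ge1+\sqrt b$, which is false.

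For real $t$, let $k(w):=\Im f_t(w)$, a multiple of $\cP(w,t)$. For $s>0$, the function $e^{isf_t}$ is bounded and holomorphic on $\HH$. Hence the variance of $e^{isf_t(\hat w)}$ is $1-e^{-2sk(w)}$. The Efron-Stein inequality~\cite{ES} bounds the variance of a function of two independent variables by the sum of its two mean conditional variances, with equality only for a sum of functions of one variable. Applied to $e^{isf_t(Z+bZ')}$, it gives
$$1-e^{-2sk(i+ib)}<\E\big[1-e^{-2sk(i+bZ)}\big]+\E\big[1-e^{-2sk(Z+ib)}\big].$$
Integrating against $s^{-3/2}ds$ gives~\eqref{e:two} for $k^{1/2}$ with strict inequality, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:upper}]
Let $F:=\max(\Phi_\tau,\kappa\Phi)$, so that $F\asymp\Phi$. By Lemma~\ref{l:sph}(iii), $F$ is $\delta_0$-regular when $\tau_0$ is small, and $F=\Phi_\tau$ on $\{d\le\ell\}$. Elsewhere $F-\Phi_\tau\le CLe^{-\ell/2}$. Therefore
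\begin{equation}\label{e:super}
PF\le\lambda(\tau)F+CLe^{-\ell/2}.
\end{equation}
By Lemma~\ref{l:sph}(ii), $\Phi(w)\le CL\sqrt{\Im w}+C/N$. Use the gradient bound when $|w-w'|\le\Im w/2$, and $F\le C\Phi$ otherwise. This gives
\begin{equation}\label{e:holder}
|F(w)-F(w')|\le CL|w-w'|^{1/2}+C/N.
\end{equation}

Let $T$ consist of a root carrying $K$ bushes. For $1\le k\le L^5+1$, put
$$M_k:=\max\big\{\E_{n,m}F(\G_{11}):\ N-k|T|\le n\le N,\ 1\le m\le Kk|T|\big\}.$$
Take $(n,m)$ in the range defining $M_k$, with $k\le L^5$, and explore $T$. As $F$ is bounded, failures affect the expectations below by at most $L^C/N\le\sqrt\eta$.

Let $\Gamma,\Gamma_1,\ldots,\Gamma_K$ be the values~\eqref{e:rec} at the root and at its children. Given the base, the $\Gamma_j$ are independent. Apply Lemma~\ref{l:sub} to $F\circ f_U$, where $U$ is the potential at the root, and to the points $i\eta,\Gamma_1,\ldots,\Gamma_K$. The term corresponding to $i\eta$ is at most $CL\sqrt\eta$, since $2\cosh d(f_x(i\eta))\ge1/\eta$ for every $x$. To the other terms we apply Lemma~\ref{l:bush} and~\eqref{e:super}. We obtain
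\begin{equation}\label{e:step}
\E F(\Gamma)\le(\lambda(\tau)+CL^{-10})\sum_{j=1}^K\E F(\Gamma_j)+CL(\sqrt\eta+e^{-\ell/2}).
\end{equation}

We now undo the tree approximation, for $T'=T$ and for $T'$ equal to $T$ without its root. The norms of $G_{T'}$ and $G^0_{T'}$ are at most $1/\eta$. So by Lemma~\ref{l:weak} their means, given the base, are at most $CL|T|$. Since $G_{T'}-G^0_{T'}=G^0_{T'}\cE G_{T'}$, Cauchy-Schwarz gives
$$\E\|G_{T'}-G^0_{T'}\|^{1/2}\le L^C\,\E\|\cE\|^{1/2}\le L^C\theta^{-1/4}(\sqrt\eta+M_{k+1}).$$
The last step uses~\eqref{e:E}, the bound~\eqref{e:cyc1} for the base, and Lemma~\ref{l:sph}(v). By~\eqref{e:holder}, up to errors of this form we may replace $\E F(\Gamma)$ in~\eqref{e:step} by $\E_{n,m}F(\G_{11})$, and $\E F(\Gamma_j)$ by $\E_{n-1,m+K-1}F(\G_{11})$. For large $A$, we conclude that
$$M_k\le(1-L^{-3}/2)M_{k+1}+CL(\sqrt\eta+e^{-\ell/2}).$$
Since $M_k\le C$ for all $k$, iterating gives $M_1\le CL^4(\sqrt\eta+e^{-\ell/2})$.

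W.h.p. the vertex $o$ carries no loop. Deleting it then leaves $\cG(N-1,K+1)$, and $h\le\eta+(K+1)\sum_jy_j$. Lemma~\ref{l:sph}(v) and Markov's inequality finish the proof.
\end{proof}

\section{The lower bound}\label{s:lower}

In~\cite[Section 5]{Ber}, selection is shown to act because the population in a tube would otherwise exceed $N$. We argue in the same way. If all the imaginary parts in the base were very small, the recursion along a long path would be linear, and the mean number of greedy paths from a vertex would exceed one. In this section, $\ell:=(1+\delta)\pi/\tau$, and we assume that $K\lambda(\tau)\ge1$.

\begin{prop}\label{p:lower}
If $K\lambda(\tau)\ge1$, then w.h.p. $h\ge L^{-C}e^{-(1+\delta)\pi/\tau}$.
\end{prop}

\subsection{Growth in the tube}
Let $\Theta:=\Phi_\tau+\kappa\Phi$, $\Psi:=\max(\Theta,0)\mathbf 1\{d\le\ell\}$, and $\Omega:=\{\Psi>0\}$. By Lemma~\ref{l:sph}, $\Theta<0$ when $\ell\le d\le3\pi/(2\tau)$. So $\Psi$ is continuous, and $\Psi$ and its gradient are bounded by $C\Phi$. Also, $\Psi\ge c$ on any fixed compact set, if $\tau_0$ is small.

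\begin{lemma}\label{l:growth}
On $\Omega$, we have $KP\Psi\ge\Psi+c\tau^2\Phi$.
\end{lemma}

\begin{proof}
By~\eqref{e:taylor}, on $\Omega$,
$$KP\Theta=K\lambda(\tau)\Theta+\kappa K(\lambda(0)-\lambda(\tau))\Phi\ge\Psi+c\tau^2\Phi.$$
Everywhere, $\Psi\ge\Theta-C\tau^{-1}e^{-3\pi/(4\tau)}$. On $\Omega$ we have $\Phi\ge ce^{-3\pi/(5\tau)}$, since $\delta<1/5$. So this loss is negligible compared with $\tau^2\Phi$ when $\tau_0$ is small.
\end{proof}

\subsection{Greedy paths}
Let $p_1:=\lceil L^4\rceil$ and $p:=p_1+\lceil2L\rceil$. Let $T$ be the tree formed by a path $x_0,\ldots,x_p$, rooted at $x_0$, with $K-1$ bushes attached to each $x_k$. It can be glued to $m_0:=(K-1)|T|+1$ free half-edges, and we agree that the first one is glued to $x_p$. Put
$$B:=m_0L^{20},\qquad a:=B^{-4}e^{-\ell}.$$
For a base $\cG(n,m)$ with $m_0\le m\le Km_0$, let $Y:=\eta+\max_{j\le m}y_j$ and
$$\cD:=\big\{|\G_{jj}|\le B\text{ and }|\G_{jk}|\le\theta^{-1/15}Y\text{ for all }j\ne k\big\}.$$
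By Lemma~\ref{l:weak} and~\eqref{e:cyc2}, $\cD$ holds w.h.p. On $\cD$, the bound~\eqref{e:E} gives
\begin{equation}\label{e:small}
\|\cE\|\le L^C\theta^{-1/15}Y.
\end{equation}

\begin{lemma}\label{l:greedy}
For $m_0\le m\le Km_0$, we have $\P_{n,m}(\cD,\ Y\le a)\le e^{-cL^2}$.
\end{lemma}

\begin{proof}
Glue $T$ to the base. Call the path \emph{greedy} if the following holds for every $k<p_1$: after deleting $x_0,\ldots,x_k$, the quantity $\Im G(v,v)$ is strictly larger at $v=x_{k+1}$ than at the other children of $x_k$.

In an exploration, the half-edge followed by the path is uniform among $K$ choices, given the graph, the potentials and the previous steps. At most one of these choices is strictly best. The glued graph is a graph of the type $\cG(n',m')$, conditioned on the success of the exploration. Hence
\begin{equation}\label{e:unique}
\P(\text{the path is greedy})\le2K^{-p_1}.
\end{equation}

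Now condition on a base such that $\cD$ holds, $Y\le a$, and $y_1=\max_jy_j$. We show that the path is then greedy with probability at least $K^{-p_1}e^{cL^2}$. By~\eqref{e:unique} and exchangeability, this proves the lemma.

Write~\eqref{e:rec} along the path as
$$w_k:=\Gamma_{x_k}=f_{U_{x_k}}(\zeta_k),\qquad\zeta_k:=i\eta+s_k+w_{k+1},\qquad w_{p+1}:=\G_{11},$$
where $s_k$ is the sum of the values of the bushes at $x_k$. Let $\mathcal H_k$ be the event that the matrix $G^0$ of each of these bushes has norm at most $B$. By Lemma~\ref{l:weak}, $\P(\mathcal H_k^c)\le CL^{-20}$. On $\mathcal H_k$,
\begin{equation}\label{e:side}
\eta+\Im s_k\le CB^2Y\le CB^{-2}e^{-\ell}.
\end{equation}
We reveal the potentials from $k=p$ down to $k=0$, and require $\mathcal H_k$ at every step.

\emph{Entering the tube.} At $k=p$, require $|U_{x_p}|\le2$ and $|U_{x_p}-\Re\zeta_p|\ge1$. Since $\Im\zeta_p\ge Y$ and $|\zeta_p|\le CB$, we get $|w_p|\le1$ and $\Im w_p\ge cY/B^2$. For $p_1\le k<p$, require $|s_k|\le C$ and $U_{x_k}-\Re\zeta_k\in[1/4,1/2]$. By induction, $|w_k|\le4$ and $\Im\zeta_k\le5$, and so
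$$\Im w_k\ge\min(2\Im w_{k+1},1/6).$$
By (A1) and Lemma~\ref{l:weak}, each of these steps has conditional probability at least $c$. Recall that $Y\ge1/N$. So, with probability at least $N^{-C}$, we reach a point with $|w_{p_1}|\le4$ and $\Im w_{p_1}\ge1/6$. There $\Psi\ge c$.

\emph{Staying in the tube.} Let $k<p_1$ and $w_{k+1}=w\in\Omega$, so that $\Im w\ge e^{-\ell}$. Form $\xi'$ from $U_{x_k}$ and the bushes at $x_k$, as in Lemma~\ref{l:bush}. Suppose that $\mathcal H_k$ holds, and that the $K$ variables $Z$ used in $\xi'$ are at most $B$ in absolute value. Then~\eqref{e:side} gives $\dist(w_k,f_{\xi'}(w))\le C/B$, because $f_{U_{x_k}}$ is an isometry. By Lemmas~\ref{l:bush} and~\ref{l:growth},
$$\E[\Psi(w_k);\mathcal H_k\mid w_{k+1}=w]\ge P\Psi(w)-CL^{-10}\Phi(w)\ge K^{-1}(1+c\tau^2)\Psi(w).$$
Iterate this inequality, and use $\Psi\le C$. We find that all our requirements hold, together with $w_k\in\Omega$ for all $k\le p_1$, with probability at least
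$$N^{-C}K^{-p_1}(1+c\tau^2)^{p_1}\ge K^{-p_1}e^{cL^2}.$$

\emph{The path is then greedy.} Let $h_j:=\Im\zeta_j$. On the event just constructed, $h_j\ge L^{-C}Y$ for all $j\le p$. Also $|w_j|^2=\Im w_j/h_j\le h_{j-1}/h_j$. Fix $k<p_1$, let $T':=T\setminus\{x_0,\ldots,x_k\}$, and write $G^0:=G^0_{T'}$. For $k<j\le l$, we have $|G^0(x_j,x_j)|\le1/h_j$ and $G^0(x_j,x_l)=G^0(x_j,x_j)\,w_{j+1}\cdots w_l$. Therefore
$$|G^0(x_j,x_l)|^2\le\frac1{h_jh_l},\qquad|G^0(x_{k+1},x_l)|^2\le\frac{\Im w_{k+1}}{h_l}.$$
By Schur's formula, the remaining entries are expressed through these and the Green functions of the bushes, whose norms are at most $B$. Hence
$$\|G^0\|\le L^C/Y,\qquad\|G^0(\cdot,x_{k+1})\|^2\le L^C\Im w_{k+1}/Y.$$
By~\eqref{e:small}, $\|\cE\|\,\|G^0\|\le1/2$ for large $A$. The Neumann series then gives
$$|G_{T'}(v,v)-G^0(v,v)|\le2\|\cE\|\,\|G^0(\cdot,v)\|^2.$$
For $v=x_{k+1}$, we get $\Im G_{T'}(v,v)\ge\Im w_{k+1}/2\ge e^{-\ell}/2$. Any other child $v$ of $x_k$ is the root of a bush which is a component of $T'$. So $\|G^0(\cdot,v)\|\le B$, and~\eqref{e:side} gives $\Im G_{T'}(v,v)\le CB^{-2}e^{-\ell}$. The path is greedy.
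\end{proof}

\subsection{Back to the regular graph}

\begin{proof}[Proof of Proposition~\ref{p:lower}]
Explore the ball around $o$ of radius $R$, where $R$ is the least integer with $m:=(K+1)K^R\ge m_0$. Note that $R\le C\log L$. W.h.p. the exploration succeeds and, by Lemma~\ref{l:greedy}, the base satisfies $\cD$ and $Y>a$. Condition on such a base, and let $G^0$ be the tree approximation on the ball. By Lemma~\ref{l:weak} and~\eqref{e:small}, w.h.p.
$$|G(o,o)-G^0(o,o)|\le L^C\theta^{-1/15}Y.$$

Let $v$ be the vertex of the ball glued to a half-edge with maximal $y_j$. The Ward identity for $G^0$ gives $\Im G^0(o,o)\ge Y|G^0(o,v)|^2$. After eliminating the vertices off the path from $o$ to $v$, the number $1/G^0(o,v)$ is a tridiagonal determinant. Its modulus is at most $\prod_u(3+|U_u|+|s_u|)$, where $u$ runs over the path, and $s_u$ is the sum of the values of the children of $u$ off the path.

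These factors are independent. By Lemma~\ref{l:weak}, their square roots have mean at most $C$, except for $u=v$, where the bound is $C\sqrt B$. So $\E|G^0(o,v)|^{-1/2}\le L^C$. For large $A$, it follows that w.h.p. $\Im G(o,o)\ge L^{-C}Y\ge L^{-C}a$. Finally $h=\Im G(o,o)/|G(o,o)|^2$, and $|G(o,o)|\le L$ w.h.p.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{t:main} and~\ref{t:polylog}]
Fix $A$ large enough for all the above; constants may now depend on it. By Proposition~\ref{p:red}, it is enough to prove the claimed bounds w.h.p. for $h/\eta$ in place of $\cN$. We already have $1\le h/\eta\le N$ w.h.p.

Take $\tau=s\pi/L$, with $s\ge1/3$ constant. By~\eqref{e:taylor},
$$L^2\log(K\lambda(\tau))=\frac{\pi^2\sigma^2}2(\alpha_N-s^2)+o(1).$$
Consider any sequence of parameters along which $\alpha_N\to\alpha\in[-\infty,\infty]$. By Propositions~\ref{p:upper} and~\ref{p:lower}, w.h.p.
\begin{align*}
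h/\eta&\le L^C\big(1+N^{1-(1-\delta)/s}\big)&&\text{if }s^2>\alpha,\\
h/\eta&\ge L^{-C}N^{1-(1+\delta)/s}&&\text{if }s^2<\alpha.
\end{align*}
Since $\delta$ and $s$ are arbitrary, Theorem~\ref{t:main} follows. For Theorem~\ref{t:polylog}(i), choose $s<1$ with $s^2>1-\delta_1$, and then $\delta<1-s$. For Theorem~\ref{t:polylog}(ii), apply Proposition~\ref{p:lower} with a small constant $\tau$.
\end{proof}

\section{The Cauchy case and the case of strong disorder}\label{s:examples}

\subsection{Assumption (A2) for Cauchy disorder}
By~\eqref{e:proj}, the value at the root is distributed as $\hat w$, where $w$ is computed from the boundary values by the deterministic recursion $w=-1/(E+iW+\sum_jw_j)$. After two steps, the values lie in a fixed compact subset of $\HH$, and their imaginary parts are at most $1/W$. Put $\Delta(w,w'):=|w-w'|/\sqrt{\Im w\Im w'}$, as in~\cite{FHS,DS}. For two such sets of inputs, Cauchy-Schwarz gives
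$$\Delta(w,w')=\frac{|\sum_j(w_j-w_j')|}{\sqrt{(W+\sum_j\Im w_j)(W+\sum_j\Im w_j')}}\le\frac K{K+W^2}\max_j\Delta(w_j,w_j').$$
So (A2) holds, and $\mu$ is the law of $\hat w_*$, where $w_*\in\HH$ solves $w_*=-1/(E+iW+Kw_*)$.

\subsection{Assumption (A2) at strong disorder}
Assume that $\rho$ is Lipschitz and that $W\ge2$. We follow the density $p$ of $1/X_v$ in the norm $\|p\|:=\|p\|_1+W\|p\|_\infty$. This norm is at most $C_\rho$ after one step. Translating the density of $U$ by $x$ changes it by at most $C_\rho\min(1,|x|/W)$ in norm. Hence, replacing the density $p_1$ at one child by $p_2$ changes the density at its parent by at most
$$C_\rho\int\min\Big(1,\frac1{W|s|}\Big)|p_1-p_2|(s)\,ds\le C'_\rho\,\frac{\log W}{W^2}\,\|p_1-p_2\|,$$
as one sees by splitting the integral at $|s|=W$. If $W^2\ge2C_\rho'K\log W$, the diameter of the set of possible densities is therefore at least halved at each generation. The densities at later generations are mixtures of those at earlier ones, so (A2) follows.

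\subsection{The band centre for Cauchy disorder}

\begin{proof}[Proof of Theorem~\ref{t:cauchy}]
The density $\nu$ is Cauchy, with parameters analytic in $(E,W)$. So $\eps$ and $\sigma^2$ are smooth. At $E=0$, we have $w_*=ig$ with $1/g=W+Kg$, and $\xi$ is centred with scale $s=1/g-g$. As $W$ goes from $0$ to $\infty$, $g$ decreases from $K^{-1/2}$ to $0$, and $ds/dW>0$.

Let $\phi(x):=(1+x^2)^{-1/2}u_{1/2}(1/x)$, an even function in $L^2$, and let $\mathcal F\phi$ be its Fourier transform. Recall that the left eigenfunction of $\cL_{1/2}$ is $u_{1/2}(1/t)$. By first order perturbation theory, $\partial_s\lambda_{1/2}$ has the sign of
$$\iint\phi(t)\,\partial_s\nu(t+x)\,\phi(x)\,dt\,dx=-\frac1{2\pi}\int|k|e^{-s|k|}|\mathcal F\phi(k)|^2\,dk<0.$$

Next, the function $u(t):=\big((1+t^2)/(g^{-2}+t^2)\big)^{1/2}$ satisfies
$$\cL_{1/2}u(t)=g\,(1+t^2)^{1/2}\,\E|\xi-t+ig|^{-1}.$$
Since $\E(\xi-t+ig)^{-1}=(i/g-t)^{-1}$, this is at least $g\,u(t)$. For small $g$, direct integration bounds it by $Cg\log(1/g)\,u(t)$, with $C$ absolute. So $K\lambda_{1/2}\ge Kg>1$ for small $W$, and $\lambda_{1/2}\to0$ as $W\to\infty$. This gives the existence and uniqueness of $W_c$.

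With the stated choice of $W$ and $I$, we have $\alpha_N\to b/b_c$ uniformly on $I$, and Theorem~\ref{t:main} applies.
\end{proof}

\section{Concluding remarks}\label{s:remarks}

\begin{remark}
The constant in Theorem~\ref{t:main} has a short heuristic explanation. Once weighted by $\Phi$, the distance $d$ along a path behaves like a centred walk with variance $\sigma^2$ per step, and the total weight of all paths grows at rate $\eps$. Keeping the walk in $[0,\ell]$ costs $\pi^2\sigma^2/(2\ell^2)$ per step. So imaginary parts settle at $e^{-\ell}$, with $\ell=\pi\sigma/\sqrt{2\eps}$. This width, measured in units of the level spacing $1/N$, is $\cN$.
\end{remark}

\begin{remark}
As in~\cite{Ber}, both bounds need more than $\log^3N$ steps of the recursion. This is far beyond the diameter of the graph, so no comparison with a ball of the tree is available. The argument works because we only ever remove a thin neighborhood of one path.
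\end{remark}

\begin{remark}
Our results describe where the $\ell^2$ mass of most eigenvectors lies, so $D$ is the exponent usually called $D_1$. They do not control exceptional eigenvectors, $\ell^q$ norms for $q>2$, or eigenvalue statistics. Compactly supported densities are excluded by (A1), and we have not verified (A2) near the transition for non-Cauchy densities at small degree.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AAT} R.~Abou-Chacra, P.~W. Anderson, and D.~J. Thouless. A selfconsistent theory of localization. {\em J. Phys. C}, 6:1734--1752, 1973.

\bibitem{AL} A.~Aggarwal and P.~Lopatto. Mobility edge for the Anderson model on the Bethe lattice. {\em arXiv:2503.08949}, 2025.

\bibitem{AM} M.~Aizenman and S.~Molchanov. Localization at large disorder and at extreme energies: an elementary derivation. {\em Comm. Math. Phys.}, 157:245--278, 1993.

\bibitem{AW} M.~Aizenman and S.~Warzel. Resonant delocalization for random Schr\"odinger operators on tree graphs. {\em J. Eur. Math. Soc.}, 15:1167--1222, 2013.

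\bibitem{AS} N.~Anantharaman and M.~Sabri. Quantum ergodicity for the Anderson model on regular graphs. {\em J. Math. Phys.}, 58:091901, 2017.

\bibitem{Bap} V.~Bapst. The large connectivity limit of the Anderson model on tree graphs. {\em J. Math. Phys.}, 55:092101, 2014.

\bibitem{BHY} R.~Bauerschmidt, J.~Huang, and H.-T. Yau. Local Kesten-McKay law for random regular graphs. {\em Comm. Math. Phys.}, 369:523--636, 2019.

\bibitem{Ber} J.~B\'erard. An example of Brunet-Derrida behavior for a branching-selection particle system on $\mathbb Z$. {\em arXiv:0810.5567}, 2008.

\bibitem{BG} J.~B\'erard and J.-B. Gou\'er\'e. Brunet-Derrida behavior of branching-selection particle systems on the line. {\em Comm. Math. Phys.}, 298:323--342, 2010.

\bibitem{Bir} G.~Birkhoff. Extensions of Jentzsch's theorem. {\em Trans. Amer. Math. Soc.}, 85:219--227, 1957.

\bibitem{BRT} G.~Biroli, A.~C. Ribeiro-Teixeira, and M.~Tarzia. Difference between level statistics, ergodicity and localization transitions on the Bethe lattice. {\em arXiv:1211.7334}, 2012.

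\bibitem{Bol} B.~Bollob\'as. A probabilistic proof of an asymptotic formula for the number of labelled regular graphs. {\em European J. Combin.}, 1:311--316, 1980.

\bibitem{BD} \'E.~Brunet and B.~Derrida. Shift in the velocity of a front due to a cutoff. {\em Phys. Rev. E}, 56:2597--2604, 1997.

\bibitem{DAKS} A.~De~Luca, B.~L. Altshuler, V.~E. Kravtsov, and A.~Scardicchio. Anderson localization on the Bethe lattice: nonergodicity of extended states. {\em Phys. Rev. Lett.}, 113:046806, 2014.

\bibitem{DS} R.~Drogin and C.~K. Smart. The regular tree Anderson model at low disorder. {\em arXiv:2511.10564}, 2025.

\bibitem{ES} B.~Efron and C.~Stein. The jackknife estimate of variance. {\em Ann. Statist.}, 9:586--596, 1981.

\bibitem{FHS} R.~Froese, D.~Hasler, and W.~Spitzer. Absolutely continuous spectrum for the Anderson model on a tree: a geometric proof of Klein's theorem. {\em Comm. Math. Phys.}, 269:239--257, 2007.

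\bibitem{FM} Y.~V. Fyodorov and A.~D. Mirlin. Localization in ensemble of sparse random matrices. {\em Phys. Rev. Lett.}, 67:2049--2052, 1991.

\bibitem{Kle} A.~Klein. Extended states in the Anderson model on the Bethe lattice. {\em Adv. Math.}, 133:163--184, 1998.

\bibitem{KAI} V.~E. Kravtsov, B.~L. Altshuler, and L.~B. Ioffe. Non-ergodic delocalized phase in Anderson model on Bethe lattice and regular graph. {\em Ann. Physics}, 389:148--191, 2018.

\bibitem{LL} S.~Liu and P.~Lopatto. Mobility edge for the Anderson model on random regular graphs. {\em arXiv:2603.14230}, 2026.

\bibitem{MD} J.~D. Miller and B.~Derrida. Weak-disorder expansion for the Anderson model on a tree. {\em J. Statist. Phys.}, 75:357--388, 1994.

\bibitem{MG} C.~Monthus and T.~Garel. Anderson transition on the Cayley tree as a traveling wave critical point for various probability distributions. {\em J. Phys. A}, 42:075002, 2009.

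\bibitem{Pem} R.~Pemantle. Search cost for a nearly optimal path in a binary tree. {\em Ann. Appl. Probab.}, 19:1273--1291, 2009.

\bibitem{PW} R.~Poudevigne and P.~Wildemann. $\mathbb H^{2|2}$-model and vertex-reinforced jump process on regular trees: infinite-order transition and an intermediate phase. {\em arXiv:2309.01221}, 2023.

\bibitem{TM} K.~S. Tikhonov and A.~D. Mirlin. Critical behavior at the localization transition on random regular graphs. {\em Phys. Rev. B}, 99:214202, 2019.

\bibitem{TMS} K.~S. Tikhonov, A.~D. Mirlin, and M.~A. Skvortsov. Anderson localization and ergodicity on random regular graphs. {\em Phys. Rev. B}, 94:220203, 2016.

\end{thebibliography}

\end{document}
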